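\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{thm}

\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
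\newcommand{\bu}{\bullet}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Rind}{Rind}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Cohomology of the first Frobenius kernel]{Cohomology of the first Frobenius kernel\\ below the Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{20G10, 17B56, 14M15, 14F17}

\keywords{Frobenius kernel, restricted nullcone, cotangent bundle, good filtration}

\begin{abstract}
We determine the cohomology algebra of the first Frobenius kernel of a simple, simply connected algebraic group $G$ in every very good characteristic $p$. It is concentrated in even degrees and is, up to Frobenius twist, the coordinate algebra of the normalization of the $p$-nilpotent cone $\cN_p(\fg)$. In particular, it is a Gorenstein domain, and after untwisting it has a good filtration. The main step is a vanishing theorem, valid for every good prime and every parabolic subgroup $P \subset G$: the structure sheaf of the cotangent bundle of $G/P$ has no higher cohomology, nor does any dominant line bundle on it.
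\end{abstract}

\maketitle

\section{Introduction}

Our aim is to compute the cohomology algebra $H^\bu(G_{(1)},k)$ of the first Frobenius kernel of a simple, simply connected algebraic group $G$ without the classical hypothesis that the characteristic $p$ of $k$ exceed the Coxeter number $h$. This algebra is also the restricted cohomology of the Lie algebra $\fg$ of $G$. We show that for every very good prime $p$ there is an isomorphism of graded $G$-algebras
$$H^\bu(G_{(1)},k)^{(-1)} \ \simeq \ k[T^*(G/P)],$$
where $P$ is a parabolic subgroup determined by the coroots of height divisible by $p$, and fiberwise linear functions on the cotangent bundle have degree 2 (Theorem \ref{main}). Consequently, $H^\bu(G_{(1)},k)^{(-1)}$ is the integral closure of the coordinate algebra of the variety $\cN_p(\fg)$ of $p$-nilpotent elements (Corollary \ref{normalization}). The same statements hold for $GL_n$ and every prime.

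The variety $\cN_p(\fg)$ is the first of the varieties $V_r(G)$ of infinitesimal 1-parameter subgroups in which support varieties lie. E. Friedlander \cite{F} assembles these varieties into a support theory for rational $G$-modules, and that theory is tied to cohomology only through the Frobenius kernels. The tie is the theorem of A. Suslin, Friedlander and C. Bendel \cite{SFB1}, \cite{SFB2} that $k[V_r(G)]$ agrees with the cohomology of $G_{(r)}$ up to nilpotents and $p$-th powers. This leaves open what the cohomology algebra actually is, even for $r=1$.

For $p > h$, that question was answered by Friedlander and B. Parshall \cite{FP1} (for $p \geq 3h-1$) and by H. Andersen and J. Jantzen \cite{AJ}: one obtains the coordinate algebra of the nilpotent cone. Andersen and Jantzen also treat some smaller primes. For small quantum groups over the complex numbers, Bendel, D. Nakano, Parshall and C. Pillen \cite{BNPP} computed the cohomology at roots of unity of order less than $h$. They explain that their method would apply to $G_{(1)}$ if the structure sheaf of $T^*(G/P)$ were known to have no higher cohomology in characteristic $p$.

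In characteristic 0 this vanishing is a case of the Grauert--Riemenschneider theorem (see \cite{Br}), and it follows for large $p$ by spreading out. V. Mehta and W. van der Kallen \cite{MvdK} proved it in type $A$. S. Kumar, N. Lauritzen and J. Thomsen \cite{KLT} proved it in good characteristic when $P$ is a Borel subgroup. For arbitrary $P$ their Frobenius splitting method treats line bundles which are ample on $G/P$ (see also \cite[Ch.~5]{BK}). To our knowledge, the case of the structure sheaf has remained open. In Theorem \ref{vanishing}, we prove for every good prime, every $P$, and every dominant character $\nu$ of $P$ (including $\nu = 0$) that
$$H^m(T^*(G/P),\cO(\nu)) \ = \ 0, \quad m > 0,$$
and that the module of global sections has a good filtration.

We do not study the structure sheaf directly. Instead, we find an equivariant complex $F$ on $T^*(G/P)$ which has no positive self-extensions and whose rank is prime to $p$. The trace then splits the structure sheaf off $F^\vee \otimes F$, as in the argument of D. Benson and J. Carlson \cite{BC} for modules of dimension prime to $p$. The complex $F$ is the image of a ``Bott--Samelson object'' on the Grothendieck resolution. Such objects are built from the affine braid group action of R. Bezrukavnikov and S. Riche \cite{BR}, and were studied by C. Mautner and Riche \cite{MR}; Section \ref{sec:BS} gives the part of their theory which we need. The functors relating full and partial flag varieties are variants of those of P. Achar and Riche \cite{AR}. Our Proposition \ref{key} is close to results on tilting objects in the work of Achar, N. Cooney and Riche \cite{ACR}. We prove it directly, by an argument modelled on silting reduction \cite{IY}.

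In Section \ref{sec:frob} we pass from the vanishing theorem to $G_{(1)}$. Here we follow the plan of \cite{AJ} and \cite{BNPP}, and give a uniform proof of the required multiplicity of the Steinberg module. The final section contains examples, including a formula for the rational cohomology of Frobenius twists of induced modules. We do not treat bad primes or higher Frobenius kernels, and we do not decide whether $\cN_p(\fg)$ is always normal.

In all that follows, $k$ is an algebraically closed field of characteristic $p>0$, and modules for algebraic groups are rational. A prime is \emph{good} for an irreducible root system if it divides no coefficient of the highest root, and \emph{very good} if moreover it does not divide $n$ in type $A_{n-1}$. We write $M^{(1)}$ for the Frobenius twist of $M$, and $M^{(-1)}$ for the untwist of a module on which the Frobenius kernel acts trivially. Our general reference is \cite{J1}.

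\section{Induction from a Borel subgroup}
\label{sec:ind}

This section fixes notation and records three facts about induction. The last of them, Proposition \ref{generation}, identifies the complexes annihilated by a twisted induction functor. Here $G$ is any connected reductive group with simply connected derived subgroup, and $p$ is arbitrary.

Choose a maximal torus $T$ and a Borel subgroup $B \supset T$. We denote by $X \supset \Phi$ the character group and the root system, by $W$ the Weyl group, and by $\fn \subset \fb$ the Lie algebra of the unipotent radical of $B$. The roots of $B$ are the \emph{negative} roots, so that $H^0(\lambda) = \ind_B^G \lambda$ is non-zero exactly when $\lambda$ lies in the set $X^+$ of dominant weights. Fix $\rho \in X$ with $\la \rho,\alpha^\vee\ra = 1$ for all simple roots $\alpha$, and set $w\cdot \lambda = w(\lambda+\rho)-\rho$.

A set $I$ of simple roots determines a parabolic subgroup $P = P_I \supset B$ with Lie algebra $\fp$, Levi factor $L$, root system $\Phi_I$ and Weyl group $W_I$. We write $2\rho_I$ for the sum of the roots in $\Phi_I^+$. We identify simple roots with simple reflections $s$, and write $P_s$ for the minimal parabolic subgroups.

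Let $D^b(H)$ denote the bounded derived category of finite dimensional $H$-modules. Restriction $D^b(P) \to D^b(B)$ is fully faithful by Kempf's theorem. Its right adjoint is the derived functor $\Rind_B^P$, and by Serre duality its left adjoint is
$$\ind_! N \ = \ (\Rind_B^P N^*)^* \ = \ \Rind_B^P\big(N \otimes (-2\rho_I)\big)[\dim P/B].$$
We have $\Rind_B^{P_s}(-\rho) = 0$ for every $s$. (See \cite[II.4.2, II.4.5, II.5.2]{J1}.)

\begin{prop}
\label{criterion}
For a finite dimensional $P$-module $N$, the following are equivalent.
\begin{enumerate}
\item $H^m(P,N\otimes H^0(\mu)) = 0$ for all $m > 0$ and all $\mu \in X^+$.
\item $R^m\ind_P^G N = 0$ for all $m>0$, and $\ind_P^G N$ has a good filtration.
\end{enumerate}
\end{prop}

\begin{proof}
We have $R^m\ind_P^G N = H^m(P,N\otimes k[G])$, and $k[G]$ has an ascending good filtration \cite[II.4.20]{J1}. Thus, either condition implies that these groups vanish for $m>0$. In that case $H^m(P,N\otimes H^0(\mu)) = H^m(G,\ind_P^G N \otimes H^0(\mu))$, and we apply the cohomological criterion for good filtrations \cite[II.4.16]{J1}.
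\end{proof}

\begin{prop}
\label{small}
Let $\gamma$ be a weight of $\Lambda^\bu(\fn)$.
\begin{enumerate}
\item If $\gamma+\rho$ is regular, then $\gamma = w\cdot 0$ for some $w \in W$. Each weight $w\cdot 0$ occurs exactly once in $\Lambda^\bu(\fn)$, namely as the sum of the $\ell(w)$ negative roots $\alpha$ with $w^{-1}\alpha > 0$.
\item Every composition factor of every $R^m\ind_B^G\gamma$ is trivial.
\item $\Rind_B^G(w\cdot 0) \simeq k[-\ell(w)]$.
\end{enumerate}
\end{prop}

\begin{proof}
The character $\prod_{\alpha>0}(1+e^{-\alpha})$ of $\Lambda^\bu(\fn)$ is invariant under the dot action. The only dominant weight $\leq 0$ is $0$, and it has multiplicity one. This proves (1).

For the other assertions we use Andersen's strong linkage principle in the following form \cite[II.6.13--6.16]{J1}. If $\lambda+\rho$ is dominant, then all composition factors of $R^m\ind_B^G(w\cdot\lambda)$ have highest weight $\leq \lambda$. If $\lambda$ is dominant, then the simple module of highest weight $\lambda$ occurs exactly once in $\bigoplus_m R^m\ind_B^G(w\cdot \lambda)$, in degree $\ell(w)$. Since $\gamma = w\cdot\lambda$ with $\lambda+\rho$ dominant and $\lambda \leq 0$, both (2) and (3) follow.
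\end{proof}

\begin{prop}
\label{generation}
Let $\cK_0 \subset D^b(B)$ be the triangulated subcategory generated by the restrictions of $P_s$-modules, $s \in I$. If $N \in D^b(B)$ satisfies $\ind_!(N\otimes\rho) = 0$, then $N \in \cK_0$.
\end{prop}

\begin{proof}
Let $\cJ_0$ consist of the objects $V\otimes(-\rho)$ with $V \in D^b(P)$. This is a triangulated subcategory of $D^b(B)$, and $\Hom(\cK_0,\cJ_0) = 0$ because $\Rind_B^{P_s}(-\rho) = 0$.

We claim that every character $\lambda$ lies in the triangulated subcategory generated by $\cK_0$ and $\cJ_0$. Fix a $W$-invariant rational inner product on $X$. We argue by induction on $|\lambda|$, and for a given norm by induction on $(\lambda,2\rho_I)$.

Suppose first that $\la\lambda,\alpha^\vee\ra \geq 0$ for some $\alpha \in I$. The module $\ind_B^{P_\alpha}\lambda$ lies in $\cK_0$ and has weights $\lambda,\lambda-\alpha,\ldots,s_\alpha\lambda$, each occurring once. Those different from $\lambda$ precede $\lambda$ in our induction.

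Otherwise, $\lambda+\rho$ is the lowest weight of a simple $L$-module $V$, which we view as a $P$-module. The remaining weights of $V$ are of the form $\lambda+\rho+\beta$, where $\beta$ is a non-empty sum of roots in $I$ and $|\lambda+\rho+\beta| \leq |\lambda+\rho|$. This inequality gives $|\lambda+\beta|^2 \leq |\lambda|^2 - 2(\beta,\rho) < |\lambda|^2$. So $V\otimes(-\rho) \in \cJ_0$ has the weight $\lambda$ once, and its other weights have smaller norm. This proves the claim.

By the claim and the orthogonality of $\cK_0$ and $\cJ_0$, every $N$ fits in a triangle $K \to N \to V\otimes(-\rho)$ with $K \in \cK_0$ and $V \in D^b(P)$. The orthogonality also gives $\ind_!(K\otimes \rho) = 0$, so that $V = \ind_!(N\otimes\rho)$. The proposition follows.
\end{proof}

\section{Bott--Samelson objects}
\label{sec:BS}

In this section and the next, $G$ is simple and simply connected and $p$ is good for $G$. We construct a family of equivariant complexes on the Grothendieck resolution having no positive extensions among themselves. Everything here is a variant of constructions in \cite{BR} and \cite{MR}.

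\begin{defn}
\label{categories}
Let $\tg = G\times^B(\fg/\fn)^*$, and let $R = S^\bu(\fg/\fn)$ with $\fg$ placed in degree 2. We denote by $\cD$ the bounded derived category of $G\times\bG_m$-equivariant coherent sheaves on $\tg$, or equivalently of finitely generated, graded, $B$-equivariant $R$-modules.

An object $E \in \cD$ has graded components $E_d \in D^b(B)$, which vanish for $d \ll 0$. We define the grading shift by $(E\la d\ra)_e = E_{e-d}$, and write $E \approx E'$ if $E' \simeq E\la d \ra$ for some $d$. Observe that
\begin{equation}
\label{free}
\Hom_\cD(R\otimes N\la d\ra,E) \ = \ \Hom_{D^b(B)}(N,E_d), \quad N \in D^b(B).
\end{equation}
\end{defn}

For a simple reflection $s$, let $\fu_s$ be the Lie algebra of the unipotent radical of $P_s$, let $R_s = S^\bu(\fg/\fu_s)$, and let
$$\pi_s: \tg \ \to \ \tg_s = G\times^{P_s}(\fg/\fu_s)^*$$
be the natural projective morphism. Its derived direct and inverse image functors are $\pi_{s*} = \Rind_B^{P_s}$ and $\pi_s^* = R\Lotimes_{R_s}(-)$. Both varieties are smooth of the same dimension, with canonical bundles which are trivial up to a grading shift. Hence, the right adjoint $\pi_s^!$ of $\pi_{s*}$ is a grading shift of $\pi_s^*$.

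The fiber product $\tg\times_{\tg_s}\tg$ has two irreducible components, the diagonal and a second one which we denote by $Z_s$. To describe them, let $e,h_s,f$ be the usual basis of the $\mathfrak{sl}_2$ associated to $s$, with $f \in \fn$. The fiber product lies in the $\bP^1$-bundle $\tg\times_{G/P_s}G/B$ over $\tg$. Over a point $\xi \in (\fg/\fn)^*$ it is the locus in $\bP^1$ on which $\xi(t_0^2f+t_0t_1h_s-t_1^2e)$ vanishes, that is,
\begin{equation}
\label{local}
t_1\,\big(t_0\,\xi(h_s) - t_1\,\xi(e)\big) \ = \ 0.
\end{equation}
The first factor defines the diagonal and the second defines $Z_s$.

Let $W_{ext} = W\ltimes X$ be the extended affine Weyl group, $\Sigma_{aff}$ its set of simple reflections, and $\Omega$ its subgroup of elements of length 0. The extended affine braid group has generators $\sT_w$, $w \in W_{ext}$, with relations $\sT_v\sT_w = \sT_{vw}$ whenever $\ell(vw) = \ell(v)+\ell(w)$. We use the following two theorems.

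\begin{thm}[Bezrukavnikov--Riche {\cite[1.3.2, \S 1.6]{BR}}]
\label{braid}
The extended affine braid group acts on $\cD$, up to isomorphism of functors, by autoequivalences commuting with grading shifts and with tensor products by $G$-modules. For a simple reflection $s \in W$, the element $\sT_s$ acts by a grading shift of the integral transform with kernel $\cO_{Z_s}$. For the translation $t_\lambda$ by $\lambda \in X^+$, the element $\sT_{t_\lambda}$ acts by $E \mapsto E\otimes\lambda$.
\end{thm}

\begin{thm}[Kumar--Lauritzen--Thomsen {\cite[Thms.~2, 7]{KLT}}]
\label{KLT}
For $\lambda \in X^+$ and $a \geq 0$, the module $R^m\ind_B^G(S^a(\fg/\fb)\otimes\lambda)$ is zero if $m>0$ and has a good filtration if $m = 0$.
\end{thm}

\begin{prop}
\label{Xi}
For each $s \in \Sigma_{aff}$ there is an exact functor $\Xi_s: \cD \to \cD$, commuting with grading shifts and with tensor products by $G$-modules, with the following properties.
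\begin{enumerate}
\item For each $E$ there is a triangle $E' \to \Xi_sE \to E''$ with $E' \approx E$ and $E'' \approx \sT_sE$.
\item $\Xi_s\sT_sE \approx \Xi_sE$.
\item Up to grading shifts, $\Xi_s$ is its own left and right adjoint.
\item If $s \in W$, then $\Xi_s = \pi_s^*\pi_{s*}$ and $\sT_sR \approx R$.
\end{enumerate}
\end{prop}

\begin{proof}
For $s \in W$ we set $\Xi_s = \pi_s^*\pi_{s*}$, so that (3) follows from our description of $\pi_s^!$. The equation (\ref{local}) is not a zero divisor, so the fiber product is Tor-independent and its structure sheaf is the kernel of $\Xi_s$. The ideal of $Z_s$ in this structure sheaf is the ideal of the diagonal generated by the $G$-invariant function $\xi(h_s)$. This gives (1).

By (\ref{local}) and symmetry, each projection $q_i: Z_s \to \tg$ is the blow-up of the smooth locus $\xi(h_s) = \xi(e) = 0$. Thus $q_{i*}\cO_{Z_s} = \cO_{\tg}$ in the derived sense, which gives $\sT_sR \approx R$. Since $\pi_sq_1 = \pi_sq_2$, it also gives $\pi_{s*}\sT_sE \approx \pi_{s*}E$, and so (2).

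Finally, let $s_0 \in \Sigma_{aff}$ be the reflection not in $W$. In the affine Coxeter diagram, either $s_0$ is joined to some $s \in W$ by a single bond, or an element of $\Omega$ conjugates $s_0$ into $W$. In both cases $\sT_{s_0} = b\,\sT_s\,b^{-1}$ for some simple reflection $s \in W$ and some element $b$ of the braid group. We set $\Xi_{s_0} = b\,\Xi_s\,b^{-1}$, which inherits (1), (2) and (3).
\end{proof}

\begin{defn}
\label{BS}
A \emph{Bott--Samelson object} is an object obtained from $R$ by applying finitely many of the functors $\Xi_s$ ($s \in \Sigma_{aff}$) and $\sT_\omega$ ($\omega \in \Omega$).

We denote by $\cP \subset \cD$ the class of iterated extensions of the objects $\sT_wR\la d\ra[m]$ with $w \in W_{ext}$, $d \in \Z$ and $m \geq 0$. We denote by $\cA \subset \cD$ the class of objects $A$ such that
$$\Hom_\cD\big(A,E\otimes H^0(\mu)[m]\big) \ = \ 0 \quad \text{for all } E \in \cP, \ \mu \in X^+, \ m > 0.$$
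\end{defn}

\begin{prop}
\label{positive}
\begin{enumerate}
\item $\cP$ is stable under all $\Xi_s$ and all $\sT_w$. In particular, it is stable under tensor product with dominant characters.
\item $\cA$ is stable under extensions, grading shifts, the shift $[-1]$, and the functors $\Xi_s$ and $\sT_\omega$.
\item Every Bott--Samelson object lies in $\cA\cap\cP$.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly $\cP$ is stable under each $\sT_\omega$. Let $s \in \Sigma_{aff}$ and $w \in W_{ext}$ satisfy $\ell(sw) > \ell(w)$, and put $E = \sT_wR$. Both $E$ and $\sT_sE = \sT_{sw}R$ lie in $\cP$. By Proposition \ref{Xi}(1) and (2), so do $\Xi_sE$ and $\Xi_s\sT_sE$. The triangle of Proposition \ref{Xi}(1) for $\sT_sE$ exhibits $\sT_s\sT_sE$ as the cone of a map between objects of $\cP$, so that it too lies in $\cP$. Every object $\sT_vR$ is of the form $E$ or $\sT_sE$ as above. This proves (1), and (2) follows from (1) by adjunction.

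For (3), it remains to show that $R \in \cA$, that is, that the groups
$$\Hom_\cD\big(R\la d\ra,\sT_wR\otimes H^0(\mu)[m]\big), \quad d \in \Z, \ m > 0,$$
vanish. For a simple reflection $s \in W$ we have $\sT_{sw} = \sT_s^{\pm1}\sT_w$, $\sT_{ws} = \sT_w\sT_s^{\pm1}$ and $\sT_s^{\pm1}R \approx R$. Thus, the vanishing depends only on the double coset $WwW$, and we may assume that $w = t_\lambda$ with $\lambda \in X^+$. By (\ref{free}), the group in question is then $H^m(B,R_d\otimes\lambda\otimes H^0(\mu))$. Since $B$ acts trivially on $\fb/\fn$, the module $R_d$ is filtered by modules $S^a(\fg/\fb)$. Theorem \ref{KLT} and Proposition \ref{criterion} complete the proof.
\end{proof}

\begin{ex}
\label{sl2}
Let $G = SL_2$. Then $\tg$ is the total space of $\cO(-1)^{\oplus 2}$ over $\bP^1$, and $\sT_s$ is the functor associated to the flop of the zero section. The non-trivial element $\omega \in \Omega$ satisfies $\sT_{t_\rho} = \sT_\omega\sT_s$, so that $\sT_\omega R \approx R\otimes\rho$. Thus, both $\cO$ and $\cO(1)$ are Bott--Samelson objects.
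\end{ex}

\section{Line bundles on the cotangent bundle of $G/P$}
\label{sec:vanishing}

We now fix $P = P_I$ and prove the vanishing theorem. We introduce a functor $\kappa$ from $\cD$ to complexes on $T^*(G/P)$, and show in Proposition \ref{key} that it creates no positive extensions between Bott--Samelson objects. The case $P = B$ of the vanishing theorem is Theorem \ref{KLT}, so we assume that $I$ is non-empty.

\begin{defn}
\label{kappa}
Let $R_P = S^\bu(\fg/\fp)$, a quotient of $R$. We denote by $\cD_P$ the bounded derived category of finitely generated, graded, $P$-equivariant $R_P$-modules, or equivalently of $G\times\bG_m$-equivariant coherent sheaves on $T^*(G/P) = G\times^P(\fg/\fp)^*$. We define
$$\iota: \cD_P \to \cD, \qquad \iota F \ = \ F\otimes(-\rho),$$
restricting the action of $P$ to $B$ and letting $R$ act through $R_P$. This functor has the left adjoint
$$\kappa: \cD \to \cD_P, \qquad \kappa E \ = \ \ind_!\big((R_P\Lotimes_RE)\otimes\rho\big).$$
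We denote by $\cK \subset \cD$ the triangulated subcategory generated by the images of the functors $\pi_s^*$, $s \in I$.
\end{defn}

The functor $\kappa$ commutes with grading shifts and with tensor products by $P$-modules. For $s \in I$ we have $\pi_{s*}\iota F = F\otimes\Rind_B^{P_s}(-\rho) = 0$. By adjunction, $\kappa$ annihilates $\cK$. In particular $\kappa R = 0$, which is why we need Bott--Samelson objects other than $R$.

\begin{prop}
\label{counit}
For every $E \in \cD$, let $E \to \iota\kappa E \to C_E$ be a triangle on the unit of the adjunction. Then $\kappa C_E$ is an iterated extension of objects $\kappa E\la d\ra[m]$ with $d \geq 1$ and $m \geq 1$.
\end{prop}

\begin{proof}
Put $F = \kappa E$. Applying $\kappa$ to the unit gives a section of the counit $\kappa\iota F \to F$, so that $\kappa C_E$ is isomorphic to the fiber of this counit.

The kernel of $R \to R_P$ is generated by the subspace $\fp/\fn$ of degree 2. By the Koszul resolution, the complex of $B$-equivariant $R_P$-bimodules $R_P\Lotimes_RR_P$ has cohomology $R_P\otimes\Lambda^b(\fp/\fn)\la 2b\ra$ in degree $-b$, and the two actions of $R_P$ on this cohomology agree. We truncate this complex and tensor with $F$ over $R_P$. We find that the fiber of $R_P\Lotimes_RF \to F$ is an iterated extension of the objects $F\otimes\Lambda^b(\fp/\fn)\la 2b\ra[b]$ with $b \geq 1$.

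The counit is obtained by applying $\ind_!$ to this last map. Its fiber is therefore an iterated extension of the objects
$$F\otimes\big(\Rind_B^P\Lambda^b(\fp/\fn)^*\big)^*\la 2b\ra[b], \quad b \geq 1.$$
The weights of $\Lambda^b(\fp/\fn)^*$ are sums of distinct negative roots of $L$. By Proposition \ref{small}(2) applied to $L$, the complex $(\Rind_B^P\Lambda^b(\fp/\fn)^*)^*$ is an iterated extension of objects $k[c]$ with $c \geq 0$. The proposition follows.
\end{proof}

The next proposition is a form of Nakayama's lemma modulo $\cK$.

\begin{prop}
\label{nakayama}
Let $E \in \cD$ and $e \in \Z$, and assume that $(\kappa E)_d = 0$ for all $d \leq e$. Then there is a map $E \to E'$ with cone in $\cK$ such that $E'_d = 0$ for all $d \leq e$.
\end{prop}

\begin{proof}
Suppose that $E_d = 0$ for $d < d_0$, where $d_0 \leq e$. Then $(R_P\Lotimes_RE)_{d_0} = E_{d_0}$, so that $\ind_!(E_{d_0}\otimes\rho) = (\kappa E)_{d_0} = 0$. By Proposition \ref{generation}, $E_{d_0} \in \cK_0$. Since $R\otimes N = \pi_s^*(R_s\otimes N)$ for every $P_s$-module $N$, the object $R\otimes E_{d_0}\la d_0\ra$ lies in $\cK$.

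The map $R\otimes E_{d_0}\la d_0\ra \to E$ provided by (\ref{free}) is an isomorphism in degree $d_0$. Its cone vanishes in degrees $\leq d_0$ and has the same image under $\kappa$ as $E$. We replace $E$ by this cone and repeat, finishing after finitely many steps.
\end{proof}

\begin{prop}
\label{key}
Let $A \in \cA$, $E_0 \in \cP$ and $\mu \in X^+$, and set $F = \kappa E_0\otimes H^0(\mu)$. Then
$$\Hom_{\cD_P}(\kappa A,F\la d\ra[m]) \ = \ 0 \quad \text{for all } d \in \Z, \ m > 0.$$
\end{prop}

\begin{proof}
Choose a sequence $s_1,s_2,\ldots$ in $I$ in which every element occurs infinitely often. Starting with $A_0 = A$, we define objects $A_n$ by triangles
$$A_n \ \to \ A_{n-1} \ \to \ \pi_{s_n}^!\pi_{s_n*}A_{n-1}$$
whose second map is the unit of adjunction. We consider the cohomological functor
$$\sH(E) \ = \ \varinjlim_n \ \Hom_\cD(A_n,E), \quad E \in \cD.$$
It has the following four properties.

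(a) \emph{$\sH(\iota F') = \Hom_{\cD_P}(\kappa A,F')$ for all $F' \in \cD_P$.} Indeed, each map $A_n \to A_{n-1}$ has cone in $\cK$, and so becomes an isomorphism under $\kappa$.

(b) \emph{$\sH(E\otimes H^0(\mu)[m]) = 0$ for $E \in \cP$ and $m > 0$.} Indeed, $\pi_{s}^!\pi_{s*}$ is a grading shift of $\Xi_s$, so that every $A_n$ lies in $\cA$ by Proposition \ref{positive}(2).

(c) \emph{$\sH$ vanishes on $\cK$.} If $s_n = s$, then every map $A_{n-1} \to \pi_s^!Y$ factors through the unit, and so restricts to zero on $A_n$. Thus, $\sH$ vanishes on the images of the functors $\pi_s^!$, $s \in I$. These images are stable under all shifts and generate $\cK$.

(d) \emph{There is an integer $e$ such that $\sH(E) = 0$ whenever $(\kappa E)_d = 0$ for all $d \leq e$.} To see this, write $A$ as an iterated extension of finitely many objects $R\otimes N\la d\ra$ with $N \in D^b(B)$, and let $e$ be the largest $d$ which occurs. Let $\cD_{>e}$ consist of the objects which vanish in degrees $\leq e$. By (\ref{free}), $\Hom(A,\cD_{>e}) = 0$. The functor $\pi_s^!\pi_{s*}$ has right adjoint $\pi_s^*\pi_{s*}$, which preserves $\cD_{>e}$. By induction, $\Hom(A_n,\cD_{>e}) = 0$ for all $n$. So $\sH$ vanishes on $\cD_{>e}$, and (d) follows from (c) and Proposition \ref{nakayama}.

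Now let $\cF_d$ be the class of iterated extensions of objects $F\la d'\ra[m]$ with $d' \geq d$ and $m \geq 1$. Proposition \ref{counit} tells us that
\begin{equation}
\label{step}
\kappa E \in \cF_d \quad \Longrightarrow \quad \kappa C_E \in \cF_{d+1} \ \text{ and } \ \kappa C_E[-1] \in \cF_{d+1}.
\end{equation}
We prove by descending induction on $d$ the statement
\begin{equation}
\label{claim}
\sH(E) = 0 \ \text{ for every } E \in \cD \text{ with } \kappa E \in \cF_d.
\end{equation}
For large $d$ it holds by (d), since $F$ vanishes in sufficiently low degrees. Assume that it holds for $d+1$.

First take $E = E_0\otimes H^0(\mu)\la d'\ra[m]$ with $d' \geq d$ and $m \geq 1$, so that $\kappa E = F\la d'\ra[m]$. In the exact sequence
$$\sH(E) \ \to \ \sH(\iota\kappa E) \ \to \ \sH(C_E),$$
the first term vanishes by (b), and the last by (\ref{step}) and the inductive hypothesis. By (a), we conclude that
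\begin{equation}
\label{conclusion}
\Hom_{\cD_P}(\kappa A,\cF_d) \ = \ 0.
\end{equation}

Next take any $E$ with $\kappa E \in \cF_d$. In the exact sequence
$$\sH(C_E[-1]) \ \to \ \sH(E) \ \to \ \sH(\iota\kappa E),$$
the first term vanishes by (\ref{step}) and the inductive hypothesis, and the last by (a) and (\ref{conclusion}). This proves (\ref{claim}) for $d$. Hence (\ref{conclusion}) holds for every $d$, which is the assertion of the proposition.
\end{proof}

For a character $\nu$ of $P$, we denote by $\cO(\nu)$ the pull-back to $T^*(G/P)$ of the associated line bundle on $G/P$. Thus,
$$H^m(T^*(G/P),\cO(\nu)) \ = \ \bigoplus_{a\geq 0} R^m\ind_P^G\big(S^a(\fg/\fp)\otimes\nu\big).$$

\begin{thm}
\label{vanishing}
Let $G$ be simple and simply connected, and assume that $p$ is good for $G$. Let $P \supset B$ be any parabolic subgroup, and let $\nu$ be a character of $P$ which lies in $X^+$. Then
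$$H^m(T^*(G/P),\cO(\nu)) \ = \ 0 \quad \text{for all } m > 0,$$
and each graded component of $H^0(T^*(G/P),\cO(\nu))$ has a good filtration.
\end{thm}

\begin{proof}
The rank of an object of $\cD_P$ is the alternating sum of the generic ranks of its cohomology modules. We first find a Bott--Samelson object $A$ such that $\kappa A$ has rank prime to $p$.

Consider the Grothendieck group of $\cD$ modulo the relations $[E\la 1\ra] = [E]$. The subgroup spanned by Bott--Samelson objects is stable under each $\sT_\omega$. It is also stable under each $\sT_s$, because $[\sT_sE] = [\Xi_sE]-[E]$. Hence, it contains the class of $\sT_{t_\rho}R = R\otimes\rho$. Since $2\rho-2\rho_I$ is a character of $P$,
$$\kappa(R\otimes\rho) \ = \ R_P\otimes(2\rho-2\rho_I)[\dim P/B]$$
has rank $\pm1$. The rank of $\kappa(-)$ is additive, so the required object $A$ exists.

Put $F = \kappa A$. This is a perfect complex, and the composition of coevaluation and evaluation $R_P \to F^\vee\Lotimes F \to R_P$ is multiplication by its rank. Therefore $R_P$ is a direct summand of $F^\vee\Lotimes F$ in $\cD_P$. Consequently, for $\mu \in X^+$ the group
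$$H^m\big(P,S^a(\fg/\fp)\otimes\nu\otimes H^0(\mu)\big) \ = \ \Hom_{\cD_P}\big(R_P\la 2a\ra,R_P\otimes\nu\otimes H^0(\mu)[m]\big)$$
is a direct summand of
$$\Hom_{\cD_P}\big(\kappa A,\kappa(A\otimes\nu)\otimes H^0(\mu)\la -2a\ra[m]\big).$$
By Proposition \ref{positive}, $A \in \cA$ and $A\otimes\nu \in \cP$. So the latter group vanishes for $m>0$ by Proposition \ref{key}. The theorem now follows from Proposition \ref{criterion}.
\end{proof}

\begin{cor}
\label{gorenstein}
Under the hypotheses of Theorem \ref{vanishing}, the algebra $k[T^*(G/P)]$ of global functions is a normal Gorenstein domain. Its graded character is the same as in characteristic 0.
\end{cor}

\begin{proof}
The variety $T^*(G/P)$ is smooth and irreducible, has trivial canonical bundle, and is projective over $\fg^*$. So $Y = \Spec k[T^*(G/P)]$ is a normal variety and the natural map $f: T^*(G/P) \to Y$ is projective. By Theorem \ref{vanishing}, $\mathbf Rf_*\cO = \cO_Y$. Grothendieck duality then identifies the dualizing complex of $Y$ with a shift of $\mathbf Rf_*\cO = \cO_Y$, so that $Y$ is Gorenstein. The character of each graded component is an Euler characteristic, which does not depend on the field.
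\end{proof}

\section{The cohomology algebra of $G_{(1)}$}
\label{sec:frob}

In this section, either $G$ is simple and simply connected with $p$ very good, or $G = GL_n$ with $p$ arbitrary. In both cases, $X/\Z\Phi$ has no $p$-torsion, $\fg$ carries a non-degenerate invariant form, and adjoint orbit maps are separable (see \cite[\S 2]{J3}). Theorem \ref{vanishing} and Corollary \ref{gorenstein} for $SL_n$ imply the same statements for $GL_n$.

We shall realize the trivial $G$-module by derived induction from a Steinberg module for a Levi subgroup. The Levi subgroup is determined by the root system
$$\Phi_0 \ = \ \{\alpha \in \Phi: \ \la\rho,\alpha^\vee\ra \in p\Z\}.$$
The following proposition is known (cf. \cite{NPV}, \cite{BNPP}); we include a short proof.

\begin{prop}
\label{levi}
There are a set $I$ of simple roots and an element $w \in W$ such that $w(\Phi_0^+) = \Phi_I^+$. Moreover, $\la w\cdot0,\alpha^\vee\ra = p-1$ for all $\alpha \in I$.
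\end{prop}

\begin{proof}
Let $\Psi$ be the dual root system, so that $\Psi_0 = \Phi_0^\vee$ consists of the roots of $\Psi$ whose height is divisible by $p$. Since $p$ is good, $\Z\Psi/\Z\Psi_0$ has no $p$-torsion \cite[I.4.3]{SS}. Hence $\Psi_0 = \Psi\cap\mathbb Q\Psi_0$, so that $\Psi_0$ is conjugate to a standard Levi subsystem \cite[VI.1.7]{Bo}. This gives $I$ and $w$. The second assertion says that every simple root of $\Psi_0^+$ has height $p$.

Suppose that $\Psi$ is classical. Its roots are the differences $\mu-\mu'$ of distinct weights of the natural representation, with $\mu' = -\mu$ excluded in types $B$ and $D$. The heights of these weights form an unbroken string, which consists of integers in types $B$ and $D$. Given a root $\mu-\mu'$ of height $jp$ with $j \geq 2$, choose a weight $\mu''$ whose height lies strictly between $\hgt\mu'$ and $\hgt\mu$ and differs from them by multiples of $p$. If possible, choose $\hgt \mu'' = 0$. In types $B$ and $D$ the prime $p$ is odd, so an equality $\mu'' = -\mu$ or $\mu'' = -\mu'$ would imply that $\hgt\mu'' \neq 0$ while height $0$ was available. Thus, $\mu-\mu''$ and $\mu''-\mu'$ lie in $\Psi_0^+$, and $\mu-\mu'$ is not simple in $\Psi_0^+$.

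Suppose that $\Psi$ is exceptional. Let $n_j$ be the number of roots of height $j$, which equals the number of exponents $\geq j$. Roots of height $p$ are simple in $\Psi_0^+$, so we must show that $\Psi_0$ has rank $n_p$. This is clear if $n_{2p} = 0$. The remaining cases are these:
$$
\begin{array}{c|ccccccc}
\Psi, \ p & F_4,\,5 & E_7,\,5 & E_8,\,7 & E_6,\,5 & E_7,\,7 & E_8,\,11 & E_8,\,13 \\ \hline
n_p,n_{2p},\ldots & 3,1 & 6,3,1 & 7,4,2,1 & 4,1 & 5,1 & 6,2 & 5,1
\end{array}
$$
In the first three, $n_p$ is already the largest possible rank of a proper Levi subsystem. In the last four, a rank greater than $n_p$ would leave at most $n_{2p}-1 \leq 1$ non-simple positive roots, and would force $\Psi_0$ to have at least five irreducible components. But a subdiagram of $E_6$, $E_7$ or $E_8$ has at most four components.
\end{proof}

For the rest of the paper we fix $I$ and $w$ as in Proposition \ref{levi}. We let $P = P_I = L\ltimes U$, and we let $\fu$ be the Lie algebra of $U$. The invariant form identifies $\fu^*$ with $\fg/\fp$, and so identifies $T^*(G/P)$ with $G\times^P\fu$. We set
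$$M \ = \ \ind_B^P(w\cdot0).$$
By Proposition \ref{levi}, $M$ is a Steinberg module for $L$, inflated to $P$. It is therefore simple and injective as an $L_{(1)}$-module \cite[II.3.18, II.10.2]{J1}. By Kempf's theorem and Proposition \ref{small}(3),
\begin{equation}
\label{trivial}
\Rind_P^GM \ \simeq \ k[-\ell(w)].
\end{equation}

\begin{prop}
\label{steinberg}
The $L$-module $(\Lambda^b(\fu^*)\otimes M)^{L_{(1)}}$ is the trivial module $k$ if $b = \ell(w)$, and is zero otherwise.
\end{prop}

\begin{proof}
This module is $\Hom_{L_{(1)}}(\Lambda^b(\fu),M)$, and the functor $\Hom_{L_{(1)}}(-,M)$ is exact. Consider an $L$-composition factor of $\Lambda^b(\fu)$, of highest weight $\gamma$, on which this functor is non-zero. By Steinberg's tensor product theorem, $\gamma \equiv w\cdot0$ modulo $pX$.

We claim that $\gamma+\rho$ is regular. If $\alpha \in \Phi_I^+$, then $\la\gamma+\rho,\alpha^\vee\ra > 0$ because $\gamma$ is dominant for $L$. If $\alpha \notin \Phi_I$, then $\la\gamma+\rho,\alpha^\vee\ra \equiv \la w\rho,\alpha^\vee\ra \not\equiv 0$ modulo $p$. By Proposition \ref{small}(1), $\gamma = w'\cdot0$ for some $w' \in W$.

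Put $x = w^{-1}w'$. Then $x\rho-\rho$ lies in $pX\cap\Z\Phi = p\Z\Phi$, so that $x$ is the linear part of an element of the affine Weyl group $W\ltimes p\Z\Phi$ which fixes $\rho$. The stabilizer of $\rho$ is generated by the reflections it contains. Hence, $x$ lies in the Weyl group of $\Phi_0$, and $w' \in W_Iw$. Since $w\rho$ and $w'\rho$ are both strictly dominant for $L$, we conclude that $w' = w$.

Conversely, Proposition \ref{small}(1) shows that $w\cdot0$ occurs exactly once in $\Lambda^\bu(\fu)$, in degree $\ell(w)$; the roots involved lie outside $\Phi_I$ because $w^{-1}\Phi_I^+$ consists of positive roots. This weight is maximal for $L$. Indeed, adding a non-empty sum of roots of $I$ to $w\rho$ increases its norm, whereas $|\gamma+\rho| \leq |\rho|$ for all weights $\gamma$ of $\Lambda^\bu(\fn)$. So $M$ occurs exactly once as a composition factor, and it contributes $\Hom_{L_{(1)}}(M,M) = k$.
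\end{proof}

Recall that for any linear algebraic group $H$ with Lie algebra $\mathfrak h$ there is a natural map of algebras $S^\bu(\mathfrak h^*)^{(1)} \to H^{2\bu}(H_{(1)},k)$, the Hochschild map (see \cite{FP1}, \cite{J2}).

\begin{prop}
\label{parabolic}
There is a natural identification $H^\bu(P_{(1)},M) = (H^\bu(U_{(1)},k)\otimes M)^{L_{(1)}}$. Through the Hochschild map, this is a free $S^\bu(\fu^*)^{(1)}$-module of rank one, generated by a $P$-invariant class $z$ of degree $\ell(w)$.
\end{prop}

\begin{proof}
The identification comes from the Lyndon--Hochschild--Serre spectral sequence, since $U$ acts trivially on $M$ and $M$ is injective for $L_{(1)}$.

We use the May spectral sequence converging to $H^\bu(U_{(1)},k)$ (see \cite[1.1]{FP1}, \cite[I.9]{J1}). It is $L$-equivariant and multiplicative. For $p$ odd, its initial term is $S^\bu(\fu^*)^{(1)}\otimes\Lambda^\bu(\fu^*)$, with $\fu^{*(1)}$ in degree 2 and $\fu^*$ in degree 1. For $p = 2$, its initial term is $S^\bu(\fu^*)$ with $\fu^*$ in degree 1, and $S^\bu(\fu^*)^{(1)}$ is the subalgebra generated by the squares. In both cases $S^\bu(\fu^*)^{(1)}$ consists of permanent cycles representing the Hochschild map. In both cases the initial term has an $L$-stable filtration by $S^\bu(\fu^*)^{(1)}$-submodules with quotients $S^\bu(\fu^*)^{(1)}\otimes\Lambda^b(\fu^*)$.

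We apply the exact functor $(-\otimes M)^{L_{(1)}}$. By Proposition \ref{steinberg}, the initial term becomes free of rank one over $S^\bu(\fu^*)^{(1)}$, on a generator of degree $\ell(w)$ and weight 0. All its non-zero degrees have the same parity, so the spectral sequence degenerates and the abutment is also free of rank one. Its component of degree $\ell(w)$ is a 1-dimensional $P$-module of weight 0, hence is trivial.
\end{proof}

\begin{thm}
\label{main}
Let $G$ be simple and simply connected with $p$ very good, or let $G = GL_n$. Let $P$ be the parabolic subgroup given by Proposition \ref{levi}.
\begin{enumerate}
\item $H^m(G_{(1)},k) = 0$ for all odd $m$.
\item There is an isomorphism of graded $G$-algebras
$$H^{2\bu}(G_{(1)},k)^{(-1)} \ \simeq \ \ind_P^GS^\bu(\fu^*) \ = \ k[T^*(G/P)].$$
It identifies the Hochschild map with pull-back along $G\times^P\fu \to \fg$.
\item Each $H^m(G_{(1)},k)^{(-1)}$ has a good filtration.
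\end{enumerate}
\end{thm}

\begin{proof}
For every $P$-module $N$ there is a spectral sequence (\cite{AJ}, \cite[I.6.12]{J1})
\begin{equation}
\label{ss}
E_2^{a,b} = R^a\ind_P^G\big(H^b(P_{(1)},N)^{(-1)}\big) \ \Longrightarrow \ H^{a+b}(G_{(1)},\Rind_P^GN)^{(-1)}.
\end{equation}
We take $N = M$. By Proposition \ref{parabolic}, $H^b(P_{(1)},M)^{(-1)}$ is $S^j(\fu^*)$ if $b = \ell(w)+2j$, and is zero for all other $b$. By Theorem \ref{vanishing}, $E_2^{a,b} = 0$ for $a > 0$. In view of (\ref{trivial}), the edge map is an isomorphism of $G$-modules
$$\Theta: \ H^m(G_{(1)},k)^{(-1)} \ \stackrel{\sim}{\to} \ \ind_P^G\big(H^{m+\ell(w)}(P_{(1)},M)^{(-1)}\big).$$
This proves (1), and (3) follows from Theorem \ref{vanishing}.

It remains to identify products. Under Frobenius reciprocity, $\Theta$ corresponds to restriction to $P_{(1)}$ followed by the map induced by the counit $\Rind_P^GM \to M$. By (\ref{trivial}), this counit is a class in $H^{\ell(w)}(P,M)$. Its restriction to $P_{(1)}$ is non-zero because $\Theta(1) \neq 0$, so we may take this restriction to be the generator $z$. Thus, $\Theta$ corresponds to the map of $P$-modules
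$$\phi: H^\bu(G_{(1)},k) \to S^\bu(\fu^*)^{(1)} \quad \text{defined by} \quad c_{|U_{(1)}}\cdot z \ = \ \phi(c)\cdot z.$$
The image of the Hochschild map is central in $H^\bu(U_{(1)},k)$. Hence,
$$\phi(cc')\cdot z \ = \ c_{|U_{(1)}}\cdot\phi(c')\cdot z \ = \ \phi(c')\phi(c)\cdot z.$$
So $\phi$ is a map of algebras, and therefore so is $\Theta$. By naturality of the Hochschild map, $\phi$ is given on $\fg^{*(1)}$ by restriction to $\fu^{*(1)}$. This proves (2).
\end{proof}

We now express the answer without reference to $P$. We give $\cN_p(\fg) = \{x \in \fg: x^{[p]} = 0\}$ its reduced structure.

\begin{cor}
\label{normalization}
Under the hypotheses of Theorem \ref{main}, the Hochschild map identifies $H^\bu(G_{(1)},k)^{(-1)}$ with the integral closure of $k[\cN_p(\fg)]$ in its field of fractions. In particular, $H^\bu(G_{(1)},k)$ is a normal Gorenstein domain. The Hochschild map is surjective if and only if $\cN_p(\fg)$ is normal.
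\end{cor}

\begin{proof}
Put $Y = \Spec H^\bu(G_{(1)},k)^{(-1)}$, a normal Gorenstein variety by Theorem \ref{main} and Corollary \ref{gorenstein}. The Hochschild map defines a finite morphism $Y \to \fg$. Its image is $\cN_p(\fg)$ by \cite{J2}, and it is injective by \cite[5.2]{SFB2}. Thus, $k(Y)$ is a purely inseparable extension of $k(\cN_p(\fg))$.

By Theorem \ref{main}(2), the composition $G\times^P\fu \to Y \to \cN_p(\fg)$ is the moment map. By Richardson's theorem \cite[4.9]{J3}, there is an element $x \in \fu$ whose $G$-orbit has dimension $2\dim\fu = \dim G\times^P\fu$. The image of the differential of the moment map at $[1,x]$ contains $[\fg,x]$, which has this same dimension because orbit maps are separable. So the moment map is generically \'etale onto its image, and $k(Y)$ is separable over $k(\cN_p(\fg))$. The two fields are therefore equal, and $Y$ is the normalization of $\cN_p(\fg)$.
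\end{proof}

\begin{remark}
Along the way we have recovered the theorem of \cite{NPV} and \cite{CLNP} that $\cN_p(\fg) = G\cdot\fu$ is irreducible, for the primes considered here.
\end{remark}

\section{Examples}
\label{sec:ex}

We conclude by making Theorem \ref{main} explicit in some cases, and by drawing two consequences for other coefficients. The hypotheses and notation of Section \ref{sec:frob} remain in force.

\begin{ex}
If $p \geq h$, then $\Phi_0$ is empty and $P = B$. Theorem \ref{main} then reduces to the computation of \cite{FP1} and \cite{AJ}.

For $G = GL_n$, write $n = ap+b$ with $0 \leq b < p$. Then $L = GL_{a+1}^{\times b}\times GL_a^{\times(p-b)}$. Closures of conjugacy classes of matrices are normal by a theorem of S. Donkin \cite{D}. Hence, $H^\bu(GL_{n(1)},k)^{(-1)}$ is the coordinate algebra of the variety of matrices $x$ with $x^p = 0$, for all $n$ and $p$. For odd $p$ this case is also accessible by combining \cite{BNPP} with \cite{MvdK}.
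\end{ex}

\begin{ex}
The algebra $H^\bu(G_{(1)},k)$ has Krull dimension $|\Phi|-|\Phi_0|$. For the exceptional groups with $2p < h$, the table in the proof of Proposition \ref{levi} gives the following.
$$
\begin{array}{c|c|c|c}
G & p & \text{type of } L & \text{Krull dimension} \\ \hline
F_4 & 5 & A_2+A_1 & 40 \\
E_6 & 5 & A_2+2A_1 & 62 \\
E_7 & 5 & A_3+A_2+A_1 & 106 \\
E_7 & 7 & A_2+3A_1 & 114 \\
E_8 & 7 & A_4+A_2+A_1 & 212 \\
E_8 & 11 & 2A_2+2A_1 & 224 \\
E_8 & 13 & A_2+3A_1 & 228
\end{array}
$$
\end{ex}

The vanishing theorem for non-trivial line bundles extends the formula of \cite{AJ} and \cite{KLT} for induced modules to the following weights.

\begin{prop}
Let $\nu \in X^+$ be a character of $P$ such that $\lambda = w\cdot0+p\nu$ is dominant. Then
$$H^{\ell(w)+2a}(G_{(1)},H^0(\lambda))^{(-1)} \ \simeq \ \ind_P^G\big(S^a(\fu^*)\otimes\nu\big), \quad a \geq 0,$$
and the cohomology vanishes in all other degrees. These modules have good filtrations.
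\end{prop}

\begin{proof}
Apply (\ref{ss}) to $N = M\otimes p\nu$. We have $\Rind_P^GN = H^0(\lambda)$ by Kempf's theorem, and $H^\bu(P_{(1)},N) = H^\bu(P_{(1)},M)\otimes p\nu$. Proposition \ref{parabolic} and Theorem \ref{vanishing} give the result.
\end{proof}

Finally, we compute some rational cohomology of $G$ itself. Let $p_a(\gamma)$ be the dimension of the $\gamma$-weight space of $S^a(\fu^*)$, that is, the number of ways of writing $\gamma$ as an unordered sum of $a$ roots in $\Phi^+\smallsetminus\Phi_I^+$.

\begin{prop}
Let $V(\lambda)$ be the Weyl module of highest weight $\lambda \in X^+$. Then $\Ext_G^m(V(\lambda)^{(1)},k) = 0$ for odd $m$, and
$$\dim\Ext_G^{2a}(V(\lambda)^{(1)},k) \ = \ \sum_{x\in W}(-1)^{\ell(x)}\,p_a(x\cdot\lambda).$$
\end{prop}

\begin{proof}
The Lyndon--Hochschild--Serre spectral sequence for $G_{(1)} \subset G$ has terms $\Ext^i_G(V(\lambda),H^j(G_{(1)},k)^{(-1)})$. These vanish for $i > 0$ by Theorem \ref{main}(3). For $i = 0$ and $j = 2a$, the dimension is the multiplicity of $H^0(\lambda)$ in a good filtration of $\ind_P^GS^a(\fu^*)$. By Theorem \ref{vanishing}, the character of this module is the Euler characteristic of $\Rind_B^GS^a(\fu^*)$, and Weyl's character formula gives the stated sum.
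\end{proof}

\begin{thebibliography}{BNPP}

\bibitem[ACR]{ACR} P. Achar, N. Cooney, S. Riche, {\em The parabolic exotic t-structure}, \'Epijournal G\'eom. Alg\'ebrique {\bf 2} (2018).

\bibitem[AR]{AR} P. Achar, S. Riche, {\em Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. {\bf 214} (2018), 289--436.

\bibitem[AJ]{AJ} H.H. Andersen, J.C. Jantzen, {\em Cohomology of induced representations for algebraic groups}, Math. Ann. {\bf 269} (1984), 487--525.

\bibitem[BNPP]{BNPP} C. Bendel, D. Nakano, B. Parshall, C. Pillen, {\em Cohomology for quantum groups via the geometry of the nullcone}, Mem. Amer. Math. Soc. {\bf 229} (2014), no. 1077.

\bibitem[BC]{BC} D. Benson, J. Carlson, {\em Nilpotent elements in the Green ring}, J. Algebra {\bf 104} (1986), 329--350.

\bibitem[BR]{BR} R. Bezrukavnikov, S. Riche, {\em Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 45} (2012), 535--599.

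\bibitem[Bo]{Bo} N. Bourbaki, {\em Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, 1968.

\bibitem[BK]{BK} M. Brion, S. Kumar, {\em Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[Br]{Br} B. Broer, {\em Line bundles on the cotangent bundle of the flag variety}, Invent. Math. {\bf 113} (1993), 1--20.

\bibitem[CLNP]{CLNP} J. Carlson, Z. Lin, D. Nakano, B. Parshall, {\em The restricted nullcone}, Contemp. Math. {\bf 325} (2003), 51--75.

\bibitem[D]{D} S. Donkin, {\em The normality of closures of conjugacy classes of matrices}, Invent. Math. {\bf 101} (1990), 717--736.

\bibitem[F]{F} E. Friedlander, {\em Support varieties for rational representations}, Compos. Math. {\bf 151} (2015), 765--792.

\bibitem[FP]{FP1} E. Friedlander, B. Parshall, {\em Cohomology of Lie algebras and algebraic groups}, Amer. J. Math. {\bf 108} (1986), 235--253.

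\bibitem[IY]{IY} O. Iyama, D. Yang, {\em Silting reduction and Calabi--Yau reduction of triangulated categories}, Trans. Amer. Math. Soc. {\bf 370} (2018), 7861--7898.

\bibitem[J1]{J1} J.C. Jantzen, {\em Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[J2]{J2} J.C. Jantzen, {\em Kohomologie von $p$-Lie-Algebren und nilpotente Elemente}, Abh. Math. Sem. Univ. Hamburg {\bf 56} (1986), 191--219.

\bibitem[J3]{J3} J.C. Jantzen, {\em Nilpotent orbits in representation theory}, in: Lie Theory, Progr. Math. 228, Birkh\"auser, 2004, 1--211.

\bibitem[KLT]{KLT} S. Kumar, N. Lauritzen, J.F. Thomsen, {\em Frobenius splitting of cotangent bundles of flag varieties}, Invent. Math. {\bf 136} (1999), 603--621.

\bibitem[MR]{MR} C. Mautner, S. Riche, {\em On the exotic t-structure in positive characteristic}, Int. Math. Res. Not. (2016), 5727--5774.

\bibitem[MvdK]{MvdK} V. Mehta, W. van der Kallen, {\em A simultaneous Frobenius splitting for closures of conjugacy classes of nilpotent matrices}, Compositio Math. {\bf 84} (1992), 211--221.

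\bibitem[NPV]{NPV} D. Nakano, B. Parshall, D. Vella, {\em Support varieties for algebraic groups}, J. Reine Angew. Math. {\bf 547} (2002), 15--49.

\bibitem[SS]{SS} T.A. Springer, R. Steinberg, {\em Conjugacy classes}, in: Seminar on algebraic groups and related finite groups, Lecture Notes in Math. 131, Springer, 1970, 167--266.

\bibitem[SFB1]{SFB1} A. Suslin, E. Friedlander, C. Bendel, {\em Infinitesimal 1-parameter subgroups and cohomology}, J. Amer. Math. Soc. {\bf 10} (1997), 693--728.

\bibitem[SFB2]{SFB2} A. Suslin, E. Friedlander, C. Bendel, {\em Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. {\bf 10} (1997), 729--759.

\end{thebibliography}
\end{document}
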